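\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{thm:main}{Main Theorem}
\newtheorem{fact}[equation]{Fact}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{question}{Question}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\AdS}{\mathrm{AdS}}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
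\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}

\begin{document}

\title[Orientation-reversing involutions and Haken manifolds]{Aspherical 3-manifolds with an \\ orientation-reversing involution are Haken}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hempel and Wang used orientation-reversing involutions of 3-manifolds to find finite covers with positive first Betti number. We show that no cover is needed to find an incompressible surface: every closed, orientable, aspherical 3-manifold with an orientation-reversing involution is Haken. The surface arises from a degeneration of four-dimensional anti-de Sitter structures.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A closed, orientable, irreducible 3-manifold $M$ is \emph{Haken} if it contains an embedded, two-sided, $\pi_1$-injective closed surface of positive genus. Such a manifold is aspherical. By geometrization and the work of Agol \cite{Agol}, every closed aspherical 3-manifold has a Haken finite cover. Few general conditions are known to force $M$ itself to be Haken. The classical ones are that $b_1(M)>0$, or that the $\mathrm{SL}(2,\mathbb{C})$-character variety of $M$ has positive dimension \cite{CS}.

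Orientation-reversing involutions were an early source of Haken covers. Hempel \cite{Hempel} and Wang \cite{Wang} showed, under hypotheses which geometrization has since made automatic, that an aspherical 3-manifold with such an involution has a finite cover with positive first Betti number. This leaves the question whether the manifold is already Haken. The answer is clear when the involution fixes a surface. The remaining case is that of a rational homology sphere on which the involution has two fixed points. Removing these points and taking the quotient gives a non-orientable manifold with two-sided projective planes, for which the usual homological construction of an incompressible surface fails. To our knowledge this case has been open.

\subsection{The main result}
We answer the question in the affirmative.

\begin{thm:main}
Every closed, orientable, aspherical 3-manifold which admits an orientation-reversing involution is Haken.
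\end{thm:main}

The theorem makes no assumption on homology. In particular, it applies to integral homology spheres. The assumption that the symmetry has order two cannot be dropped; see Remark \ref{rem:vol3}.

Geometrization reduces the Main Theorem to the case where $M$ is hyperbolic. We then deform the holonomy representation $\pi_1(M)\to\SO_0(3,1)$ inside $\SO_0(3,2)$. By a theorem of Barbot \cite{Barbot}, every such deformation, however large, is the holonomy of a quasi-Fuchsian anti-de Sitter structure on $M\times\rr$. A dimension count and a parity argument show that the involution forces the space of deformations to be non-compact; see Proposition \ref{prop:noncompact}. The Main Theorem follows by comparing this with a compactness result, which is of independent interest.

\begin{theorem}\label{thm:compact}
Let $M$ be a closed, orientable, hyperbolic 3-manifold which is not Haken. Then the connected component of the holonomy representation in $\Hom(\pi_1(M),\SO_0(3,2))$ is compact modulo conjugation.
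\end{theorem}

The analogous statement for the rank one groups $\SO(n,1)$ follows from the work of Morgan and Morgan--Shalen \cite{Morgan,MS2,MS3}. The group $\SO_0(3,2)$ has rank two, so a divergent sequence of representations yields at first only an action on a Euclidean building. We obtain a tree by bounding eigenvalues in terms of lengths in two negatively curved metrics; see Proposition \ref{prop:inequality}.

\subsection{Symmetries of non-Haken manifolds}
An orientation-reversing homeomorphism of order $2m$, with $m$ odd, has an orientation-reversing involution as its $m$-th power. This gives the first of two corollaries.

\begin{corollary}
Every periodic orientation-reversing homeomorphism of a closed, orientable, aspherical, non-Haken 3-manifold has order divisible by four.\qed
\end{corollary}

Suppose that a knot in $S^3$ is \emph{strongly amphicheiral}, that is, preserved by a smooth orientation-reversing involution. The lifts of this involution to the $m$-fold cyclic branched cover, together with the deck transformations, form a group of order $2m$. If $m$ is odd then its elements of order two reverse orientation.

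\begin{corollary}
Every aspherical cyclic branched cover of odd degree of a strongly amphicheiral knot is Haken.\qed
\end{corollary}

\subsection{Connection to a conjecture of Kapovich}
Kapovich \cite{Kapovich} conjectured that a closed hyperbolic 3-manifold whose holonomy deforms non-trivially in $\OO(4,1)$ contains an embedded quasi-Fuchsian surface. Infinitesimal deformations in $\OO(4,1)$ and in $\OO(3,2)$ are both described by $H^1(\pi_1(M);\rr^{3,1})$. Scannell \cite{Scannell} showed that this group can be non-zero for a non-Haken manifold, so an infinitesimal argument cannot prove the Main Theorem. We do not prove Kapovich's conjecture. Our argument is global, and it depends on Barbot's theorem, which has no counterpart for $\OO(4,1)$. Orientation-reversing symmetries were used earlier by Heusener--Porti \cite{HP} to produce projective deformations of orbifolds.

\section{Anti-de Sitter representations, convex pairs, and actions on trees}

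Throughout this section $M=\hh^3/\pi$ is a closed, orientable, hyperbolic 3-manifold, where $\pi<\SO_0(3,1)$.

\subsection{Anti-de Sitter space}\label{sec:ads}
Let $V=\rr^3\oplus\rr^2$. We write its vectors as $x=(x_s,x_t)$ and equip it with the form
\[\ip{x}{y}=x_s\cdot y_s-x_t\cdot y_t.\]
The Euclidean norm is denoted by $|x|$. A vector $x$ is \emph{timelike} if $\ip xx<0$, and a non-zero vector $x$ is \emph{null} if $\ip xx=0$. \emph{Anti-de Sitter space} is the connected hypersurface
\[\AdS=\{x\in V \mid \ip xx=-1\}.\]
Let $G=\OO(3,2)$ be the orthogonal group of $V$, let $G_0$ be its identity component, and let $\fg$ be its Lie algebra. Set
\[\tau=\diag(1,1,1,1,-1).\]
The elements $\pm1,\pm\tau$ represent the four components of $G$. We identify $\OO(3,1)$ with the stabilizer of the last basis vector $e_5$.

By a \emph{frame} we mean an ordered pair of vectors spanning a negative definite plane. The space of negative definite planes is contractible, so the space of frames has two components. We call them \emph{orientations}. They are preserved by $G_0$, and exchanging the two vectors of a frame changes its orientation. The orthogonal complement of a negative definite plane is positive definite. Hence for any two frames the number
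\begin{equation}\label{eqn:D}
D\big((x_1,x_2),(y_1,y_2)\big)=\ip{x_1}{y_1}\ip{x_2}{y_2}-\ip{x_1}{y_2}\ip{x_2}{y_1}
\end{equation}
is non-zero. By continuity, it is positive if and only if the frames have the same orientation.

\subsection{Quasi-Fuchsian representations}
Let $\rho_0:\pi\to G_0$ be the inclusion, and let $\QF$ be the connected component of $\rho_0$ in $\Hom(\pi,G_0)$. Barbot \cite{Barbot} proved that every element of $\QF$ is quasi-Fuchsian in the sense of Barbot--M\'erigot, or equivalently Anosov \cite{BM}. We use these results in the following form. For part (2) see also \cite{GW}, and for part (3) see also \cite{DGK1,DGK2}.

\begin{fact}[\cite{Barbot,BM}]\label{fact:barbot}
For every $\rho\in\QF$ there is a $\rho$-equivariant topological embedding $\xi$ of the sphere $\partial\hh^3$ into the space of null rays of $V$ with the following properties. Here $\Lambda\subset V-\{0\}$ is the union of the rays in the image of $\xi$.
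\begin{enumerate}
\item If $v,v'\in\Lambda$ lie on distinct rays then $\ip{v}{v'}<0$.
\item Let $g\in\pi-\{1\}$ have attracting and repelling fixed points $g^+,g^-$. There is $\lambda_\rho(g)>0$ such that $\rho(g)$ multiplies the ray $\xi(g^\pm)$ by $e^{\pm\lambda_\rho(g)}$. The other three eigenvalues of $\rho(g)$ have modulus strictly between $e^{-\lambda_\rho(g)}$ and $e^{\lambda_\rho(g)}$.
\item The action of $\pi$ on
\[\Omega=\{x\in\AdS\mid \ip xv<0\text{ for all }v\in\Lambda\}\]
is free and properly discontinuous. The intersection $C$ of $\AdS$ with the convex hull of $\Lambda$ is a non-empty subset of $\Omega$, and $C/\pi$ is compact.\qed
\end{enumerate}
\end{fact}

We set $\lambda_\rho(1)=0$. Let $K$ be the convex hull of $\Lambda\cup\{0\}$, and let
\[K^*=\{z\in V\mid \ip zv\leq0\text{ for all }v\in\Lambda\}.\]
The interior $\widehat\Omega$ of $K^*$ is defined by the corresponding strict inequalities. Since it is non-empty, $K$ is a closed convex cone and $\widehat\Omega$ is dense in $K^*$.

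\begin{lemma}\label{lem:limit:set}
Let $\rho\in\QF$.
\begin{enumerate}
\item A non-zero vector of $K^*$ is timelike or belongs to $\Lambda$. In particular, $\widehat\Omega$ is the cone over $\Omega$.
\item Either $\Lambda$ spans $V$, or $\rho$ is conjugate to $\rho_0$ in $G$.
\item If $\Lambda$ spans $V$ then the centralizer of $\rho(\pi)$ in $G$ is $\{\pm1\}$. The centralizer of $\rho_0(\pi)$ is $\{\pm1,\pm\tau\}$.
\item No non-zero totally isotropic subspace of $V$ is preserved by $\rho(\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}\hfill
\begin{enumerate}
\item Two null vectors with the same $\rr^3$-component have a non-negative product. By Fact \ref{fact:barbot} (1), the map $v\mapsto v_s/|v_s|$ is therefore injective on the rays of $\Lambda$. A continuous injection between 2-spheres is onto. Now let $z\in K^*$ be non-zero with $|z_s|\geq|z_t|$, and choose $v\in\Lambda$ with $v_s=z_s$. Then $|v_t|=|z_s|$ and $0\geq\ip zv=|z_s|^2-z_t\cdot v_t$. This forces $z_t=v_t$, so $z=v$.

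\item By part (1) and Fact \ref{fact:barbot} (1), the subspace $\Lambda^\perp$ is negative definite. Its orthogonal complement contains null vectors, so $\dim\Lambda^\perp\leq1$. Suppose that it is spanned by a timelike vector $e$. Then $\Lambda$ is one half of the light cone of $e^\perp\cong\rr^{3,1}$, and $C$ is a copy of $\hh^3$. The frames $(x,e)$ with $x\in C$ all have the same orientation, so $\rho(\pi)$ fixes $e$. The claim follows from Fact \ref{fact:barbot} (3) and Mostow rigidity.

\item An element $h$ of the centralizer preserves the attracting eigenline of every $\rho(g)$ with $g\neq1$. The points $g^+$ are dense in $\partial\hh^3$, so every $v\in\Lambda$ is an eigenvector of $h$. By Fact \ref{fact:barbot} (1), the eigenvalues on any two distinct rays have product 1. Thus $h=\pm1$ on the span of $\Lambda$, which implies both statements.

\item Let $L$ be an invariant totally isotropic subspace and let $g\neq1$. If $L$ is not orthogonal to $\xi(g^-)$ then iterating $\rho(g)$ shows that $L$ contains $\xi(g^+)$. It then contains two distinct rays of $\Lambda$, contrary to Fact \ref{fact:barbot} (1). By density we get $L\subset\Lambda^\perp$, and hence $L=0$.\qedhere
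\end{enumerate}
\end{proof}

\subsection{Convex pairs}
The unit normals of a strictly convex spacelike hypersurface in $\AdS$ form a second such hypersurface, called its dual. It will be convenient to treat the two symmetrically.

\begin{definition}\label{def:pair}
Let $\Sigma$ be a connected smooth 3-manifold without boundary, with a free, properly discontinuous and cocompact action of $\pi$. A \emph{convex pair} for $\rho\in\QF$ is a pair of smooth $\rho$-equivariant maps $p,n:\Sigma\to\AdS$ such that
\begin{enumerate}
\item $\ip pn=0$ and $\ip{dp}{n}=0$,
\item the quadratic form $\ip{dp}{dn}$ on $T\Sigma$ is positive definite.
\end{enumerate}
\end{definition}

If $(p,n)$ is a convex pair then so is $(n,p)$. Both $dp$ and $dn$ are isomorphisms onto the positive definite space $\{p,n\}^\perp$. Thus
\[I=\ip{dp}{dp},\qquad I^*=\ip{dn}{dn}\]
are $\pi$-invariant Riemannian metrics on $\Sigma$. They are complete because the action is cocompact. The second fundamental form of the immersion $p:\Sigma\to V$ is $I\cdot p+\ip{dp}{dn}\cdot n$. In particular, along a unit speed geodesic of $I$ we have
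\begin{equation}\label{eqn:geodesic}
p''=p+\kappa n,\qquad\text{where }\kappa=\ip{p'}{n'}>0.
\end{equation}
Part (1) of the next lemma is a standard argument which goes back to Mess \cite{Mess}.

\begin{lemma}\label{lem:pair}
Let $(p,n)$ be a convex pair and let $x,y\in\Sigma$.
\begin{enumerate}
\item $\Sigma$ is diffeomorphic to $\rr^3$. Moreover, $\ip{p(x)}{p(y)}\leq-1$ and $\ip{n(x)}{n(y)}\leq-1$.
\item $\ip{p(x)}{n(y)}\leq0$.
\item $(\Sigma,I)$ and $(\Sigma,I^*)$ are $\mathrm{CAT}(-1)$ spaces.
\item If $v$ is null then $\ip pv$ does not vanish identically along any geodesic of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}\hfill
\begin{enumerate}
\item We have $I=|dp_s|^2-|dp_t|^2$. Thus $p_s:\Sigma\to\rr^3$ is a local diffeomorphism which does not decrease lengths. Since $I$ is complete, $p_s$ is a covering map and hence a diffeomorphism. The map $p_t\circ p_s^{-1}$ is 1-Lipschitz, so the vector $p(x)-p(y)$ is not timelike. This gives the first inequality, and the second follows by symmetry.
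\item Consider $\varphi=-\ip{p}{n(y)}$ along the geodesic of $I$ from $y$ to $x$. It satisfies $\varphi(0)=\varphi'(0)=0$. By \eqref{eqn:geodesic} and part (1) it also satisfies $\varphi''\geq\varphi$. Therefore $\varphi\geq0$.
\item The normal vectors $p,n$ are timelike. By the Gauss equation, the sectional curvature of $I$ on a plane is $-1-\delta$, where $\delta>0$ is the determinant of $\ip{dp}{dn}$ on that plane relative to $I$. The same applies to $I^*$. Both metrics are complete and $\Sigma$ is simply connected.
\item Otherwise \eqref{eqn:geodesic} would give $v\in\{p,n\}^\perp$, and this space is positive definite.\qedhere
\end{enumerate}
\end{proof}

\subsection{Actions on trees}
The incompressible surface will be supplied by the following theorem of Morgan and Shalen.

\begin{fact}[\cite{MS2,MS3}]\label{fact:MS}
If the fundamental group of a closed, orientable, irreducible 3-manifold acts isometrically on an $\rr$-tree without a global fixed point, then the manifold is Haken.\qed
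\end{fact}

We combine it with the rescaling argument of Bestvina \cite{Bestvina} and Paulin \cite{Paulin}. Fix a finite generating set of $\pi$ and denote the word length of $g$ by $\|g\|$.

\begin{lemma}\label{lem:BP}
Suppose that $M$ is not Haken. Then there is $L>0$ such that, in every isometric action of $\pi$ on a $\mathrm{CAT}(-1)$ space, every $g\in\pi$ has translation length at most $L\|g\|$.
\end{lemma}

\begin{proof}
For such an action let $r$ be the infimum, over all points, of the largest displacement of the point by a generator. It suffices to bound $r$. Suppose that $r_i\to\infty$ for a sequence of actions. Divide the $i$-th metric by $r_i$ and choose a basepoint which every generator moves by at most 2. An ultralimit of these pointed spaces is an $\rr$-tree with an isometric action of $\pi$. Each of its points is moved by at least 1 by some generator. This contradicts Fact \ref{fact:MS}.
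\end{proof}

\section{Incompressible surfaces from orientation-reversing involutions}

In this section we prove Theorem \ref{thm:compact} and the Main Theorem. We first dispose of the cases in which no deformation theory is needed.

\subsection{Reduction to the hyperbolic case}

\begin{lemma}\label{lem:reduction}
Let $M$ be a closed, orientable, aspherical, non-Haken 3-manifold with an orientation-reversing involution. Then $M$ is hyperbolic and has an orientation-reversing isometric involution with exactly two fixed points.
\end{lemma}

\begin{proof}
The manifold $M$ is irreducible and has $b_1(M)=0$. By Perelman's geometrization theorem \cite{MT}, it is hyperbolic or Seifert fibered. In the second case it fibers over the sphere with three exceptional fibers, with non-zero Euler number and infinite fundamental group. The Euler number of such a manifold is an invariant of its oriented homeomorphism type, and it changes sign with the orientation; see \cite{NR}. Hence $M$ is hyperbolic.

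By Mostow rigidity the involution is homotopic to an isometry $\sigma$. The isometry $\sigma^2$ is homotopic to the identity, so it is the identity. At a fixed point the derivative of $\sigma$ is either a reflection or $-1$. In the first case the fixed set contains a closed, embedded, totally geodesic surface. This surface, or the boundary of its regular neighborhood, would make $M$ Haken. Thus every fixed point is isolated and has index $+1$. Since $b_1(M)=0$, the Lefschetz number of $\sigma$ equals 2.
\end{proof}

\subsection{The strategy}\label{sec:strategy}
Let $M=\hh^3/\pi$ be a closed, orientable, hyperbolic 3-manifold, and let $\sigma$ be an orientation-reversing isometric involution of $M$ with exactly two fixed points. Let $\Gamma<\OO(3,1)$ be the group of isometries of $\hh^3$ generated by $\pi$ and the lifts of $\sigma$. It contains $\pi$ with index two. After a conjugation we may assume that $\Gamma$ contains the point reflection
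\[\sigma_0=\diag(-1,-1,-1,1,1).\]
We denote the inclusion $\Gamma\to G$ again by $\rho_0$. Let $R$ be the connected component of $\rho_0$ in $\Hom(\Gamma,G)$. Every element of $R$ restricts on $\pi$ to an element of $\QF$. The set $R$ is preserved under conjugation by $G_0$ and by $\tau$, so $\tau$ induces an involution of
\[Z=R/G_0.\]
We will prove two statements.
\begin{enumerate}
\item If $M$ is not Haken then $Z$ is compact (Sections \ref{sec:existence} -- \ref{sec:compact}).
\item The space $Z$ is not compact (Sections \ref{sec:count} and \ref{sec:parity}).
\end{enumerate}
The reason for (2) is that $Z$ has expected dimension two, while $\tau$ fixes exactly one of its points. No involution of a closed surface has exactly one fixed point.

\subsection{Existence of convex pairs}\label{sec:existence}
We obtain a convex pair by thickening $C$ to a convex set with smooth boundary. Similar smoothings appear in \cite{CLTi,DGK2}.

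\begin{proposition}\label{prop:existence}
Every $\rho\in\QF$ admits a convex pair.
\end{proposition}

\begin{proof}
For $\rho_0$ we take $\Sigma=\hh^3\subset e_5^\perp$ and
\[p(x)=(x+e_5)/\sqrt2,\qquad n(x)=(x-e_5)/\sqrt2.\]
By Lemma \ref{lem:limit:set} (2) we may therefore assume that $K$ has non-empty interior.

\smallskip\noindent\emph{Step 1: a concave function.} For $x\in\widehat\Omega$ set
\[N(x)=\Big(\int_{K\cap S^4}|\ip xy|^{-5}\,dy\Big)^{-1/5}.\]
Up to a constant, the integral is the characteristic function $\int_Ke^{\ip xy}dy$ of the cone $\widehat\Omega$; see \cite{Vinberg}. Thus $N$ is smooth, positive, $\pi$-invariant and homogeneous of degree one. Differentiating twice shows that its Hessian at $x$, evaluated on a vector $u$, is $-6N(x)$ times the variance of $\ip uy/\ip xy$ with respect to the probability measure proportional to $|\ip xy|^{-5}dy$. This is negative unless $u\in\rr x$.

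\smallskip\noindent\emph{Step 2: local finiteness.} Let $z\in\widehat\Omega$. We claim that, on any given compact subset of $\widehat\Omega$, the function $\ip{\cdot}{\rho(g)z}$ is negative for all but finitely many $g\in\pi$. There is $\delta>0$ such that $-\ip zy\geq\delta|y|$ for $y\in K$. Fix $y\in C$. The set $C$ is closed in $V$ and $\pi$ acts on it properly. Hence
\[-\ip{\rho(g)z}{y}\geq\delta\,|\rho(g)^{-1}y|\longrightarrow\infty\]
as $g$ leaves every finite set. It follows that $|\rho(g)z|\to\infty$. Every limit of the vectors $\rho(g)z/|\rho(g)z|$ is therefore a null vector of $K^*$, and it lies in $\Lambda$ by Lemma \ref{lem:limit:set} (1). The claim follows.

\smallskip\noindent\emph{Step 3: a convex function.} We have $C\neq\Omega$, because $C$ is closed and $\Omega$ is a proper open subset of the connected space $\AdS$. Choose a closed invariant neighborhood $U\neq\Omega$ of $C$ in $\Omega$ with $U/\pi$ compact. Its frontier $\partial U$ in $\Omega$ is non-empty, has compact quotient, and misses $K$. For each $x\in\partial U$, separating $x$ from $K$ gives $z\in K^*$ with $\ip xz>0$, and by density we may take $z\in\widehat\Omega$. By compactness there are $z_1,\ldots,z_r\in\widehat\Omega$ such that every point of $\partial U$ has a positive product with some $\rho(g)z_i$.

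Let $\psi:\rr\to\rr$ be a smooth convex function which vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. Set
\[P(x)=\sum_{i=1}^r\sum_{g\in\pi}N(x)\,\psi\Big(\frac{\ip{x}{\rho(g)z_i}}{N(x)}\Big).\]
By Step 2 the sum is locally finite on $\widehat\Omega$. The function $(u,t)\mapsto t\psi(u/t)$ is convex for $t>0$ and non-increasing in $t$. Since $N$ is concave, each summand is convex. The function $P$ vanishes on $C$ and is positive on $\partial U$. For a large constant $\beta$ the function
\[F=\beta P-N\]
is thus negative on $C$ and positive on $\partial U$. It is smooth, invariant and homogeneous of degree one, and its Hessian at $x$ is positive on all vectors outside $\rr x$.

The set $\Omega\cap\{F\leq0\}$ is the radial projection of a convex cone. It is connected, and so it lies in $U$. Since $F$ is convex and takes negative values, 0 is a regular value. Hence $Y=\Omega\cap\{F=0\}$ is a non-empty smooth hypersurface of $\AdS$ and $Y/\pi$ is compact.

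\smallskip\noindent\emph{Step 4: the normal vector.} For $x\in Y$ write $dF_x=\ip{z(x)}{\cdot}$. Homogeneity gives $\ip{z(x)}{x}=0$, and then convexity gives $\ip{z(x)}{y}\leq F(y)<0$ for $y\in C$. The cone over $C$ is dense in $K$, so $z(x)\in K^*$. This vector is orthogonal to a point of $\Omega$, so it is not in $\Lambda$. By Lemma \ref{lem:limit:set} (1) it is timelike. Let $p:Y\to\AdS$ be the inclusion, and let $n(x)\in\AdS$ be the positive multiple of $z(x)$. The form $\ip{dp}{dn}$ is a positive multiple of the Hessian of $F$ on $TY$. Thus conditions (1) and (2) of Definition \ref{def:pair} hold.

\smallskip\noindent\emph{Step 5: an invariant component.} Each component of $Y$ is complete. As in the proof of Lemma \ref{lem:pair} (1), it projects diffeomorphically onto $\rr^3$, and so it meets the circle $\AdS\cap\{x_s=0\}$. Orient this circle, and let $u$ be its unit tangent vector at a point $x\in Y$. By \eqref{eqn:D},
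\[D\big((x,n(x)),(x,u)\big)=-\ip{n(x)}{u}.\]
Thus $dF_x(u)\neq0$, and its sign is determined by the orientation of the frame $(p,n)$ on the component. The set $\Omega\cap\{F\leq0\}$ meets the circle in an interval, so each sign occurs at most once. Therefore $Y$ has at most one component with a given orientation. Since $\rho(\pi)<G_0$, every component is invariant, and we take $\Sigma$ to be one of them.
\end{proof}

\subsection{The length inequality}
Given a convex pair and $g\in\pi$, let $\ell(g)$ and $\ell^*(g)$ be the translation lengths of $g$ on $(\Sigma,I)$ and $(\Sigma,I^*)$. The next proposition is the central step. In one dimension less, its counterpart for the boundary of the convex core corresponds, through the work of Mess \cite{Mess}, to the familiar bound on the change of lengths under an earthquake.

\begin{proposition}\label{prop:inequality}
Let $(p,n)$ be a convex pair for $\rho\in\QF$. Then for every $g\in\pi$
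\[\lambda_\rho(g)\leq\ell(g)+\ell^*(g).\]
\end{proposition}

\begin{proof}
Assume that $g\neq1$, and write $\lambda,\ell,\ell^*$ for the three numbers.

\smallskip\noindent\emph{Step 1: signs.} Choose null eigenvectors $v^\pm$ of $\rho(g)$ with eigenvalues $e^{\pm\lambda}$ and with $\ip{v^+}{v^-}=-1$. By Lemma \ref{lem:pair} (4), after changing the sign of both vectors if necessary, there is $y\in\Sigma$ with $\ip{p(y)}{v^-}<0$. By Fact \ref{fact:barbot} (2), as $k\to\infty$ the vectors $e^{-k\lambda}p(g^ky)$ converge to $-\ip{p(y)}{v^-}v^+$. Parts (1) and (2) of Lemma \ref{lem:pair} then show that $\ip{p}{v^+}\leq0$ and $\ip{n}{v^+}\leq0$ on $\Sigma$. The first of these functions is negative somewhere, so we can repeat the argument with $g^{-1}$. We conclude that the four functions
\[a=-\ip{p}{v^+},\qquad b=-\ip{p}{v^-},\qquad a^*=-\ip{n}{v^+},\qquad b^*=-\ip{n}{v^-}\]
are non-negative on $\Sigma$.

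\smallskip\noindent\emph{Step 2: an estimate along the axis.} Restrict these functions to the axis of $g$ in $(\Sigma,I)$, parametrized by arclength so that $g$ acts by $t\mapsto t+\ell$. Then
\[a(t+\ell)=e^{-\lambda}a(t),\qquad b(t+\ell)=e^{\lambda}b(t).\]
By \eqref{eqn:geodesic} we have $a''\geq a$ and $b''\geq b$. If either function had a zero then it would vanish periodically, and hence identically by convexity. Thus $a,b>0$ by Lemma \ref{lem:pair} (4).

The function $e^{-t}(a'+a)$ is non-decreasing and tends to 0 as $t\to+\infty$. The function $e^t(b'-b)$ is non-decreasing and tends to 0 as $t\to-\infty$. Therefore
\begin{equation}\label{eqn:slopes}
a'\leq-a,\qquad b'\geq b.
\end{equation}
Decompose
\[v^+=ap+a^*n-a'p'+u^+,\qquad v^-=bp+b^*n-b'p'+u^-,\]
where $u^\pm$ lie in the positive definite plane $\{p,n,p'\}^\perp$. Since $v^+$ is null, \eqref{eqn:slopes} gives
\[\ip{u^+}{u^+}=a^2+(a^*)^2-(a')^2\leq(a^*)^2.\]
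In the same way $\ip{u^-}{u^-}\leq(b^*)^2$. Hence
\[-1=\ip{v^+}{v^-}=-ab-a^*b^*+a'b'+\ip{u^+}{u^-}\leq-ab+a'b'.\]
Using \eqref{eqn:slopes} again, and in particular $(a+a')(b-b')\geq0$, we obtain
\begin{equation}\label{eqn:chain}
2ab\ \leq\ ab'-a'b\ \leq\ ab-a'b'\ \leq\ 1.
\end{equation}

Set $s=\frac12\log(b/a)$. Then $s'=(ab'-a'b)/(2ab)>0$ and $s(t+\ell)=s(t)+\lambda$. We may thus use $s\in\rr$ as a parameter on the axis. Let $c(s)=2ab$. By \eqref{eqn:chain},
\begin{equation}\label{eqn:integral}
0<c\leq1,\qquad\int_0^\lambda c(s)\,ds=\int_0^\ell(ab'-a'b)\,dt\leq\ell.
\end{equation}
Now apply the same argument to the pair $(n,p)$. The axis of $g$ in $(\Sigma,I^*)$ is parametrized by $s=\frac12\log(b^*/a^*)$, and the function $c^*(s)=2a^*b^*$ on this axis satisfies
\begin{equation}\label{eqn:integral:dual}
0<c^*\leq1,\qquad\int_0^\lambda c^*(s)\,ds\leq\ell^*.
\end{equation}

\smallskip\noindent\emph{Step 3: comparing the two axes.} By \eqref{eqn:integral} and \eqref{eqn:integral:dual}, it suffices to prove that $c(s)+c^*(s)\geq1$ for every $s$. Fix $s$ and assume, as we may, that $c,c^*<1$. Let $x$ and $x^*$ be the points with parameter $s$ on the two axes, and set
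\[m=(e^sv^++e^{-s}v^-)/\sqrt2\in\AdS.\]
Then
\[p(x)=\sqrt c\,m+w,\qquad n(x^*)=\sqrt{c^*}\,m+w^*,\]
where $w,w^*$ lie in $\{v^+,v^-\}^\perp\cong\rr^{2,1}$. They are timelike, because $\ip ww=c-1$ and $\ip{w^*}{w^*}=c^*-1$.

From $\ip{n(x)}{p(x)}=0$ we get $\ip{n(x)}{w}=-\sqrt c\,\ip{n(x)}{m}$. Substituting this into \eqref{eqn:D} gives
\[D\big((p(x),n(x)),(m,w)\big)=\ip{n(x)}{m}.\]
This number is non-zero, and it is non-positive by Step 1. So the orientation of $(m,w)$ is opposite to that of $(p,n)$, which is constant on $\Sigma$. By symmetry, the orientation of $(m,w^*)$ is opposite to that of $(n,p)$. Thus $(m,w)$ and $(m,w^*)$ have opposite orientations, which by \eqref{eqn:D} means that $\ip{w}{w^*}>0$. Lemma \ref{lem:pair} (2) and the reverse Cauchy--Schwarz inequality in $\rr^{2,1}$ now give
\[0\geq\ip{p(x)}{n(x^*)}=-\sqrt{cc^*}+\ip{w}{w^*}\geq-\sqrt{cc^*}+\sqrt{(1-c)(1-c^*)}.\]
Therefore $c+c^*\geq1$.
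\end{proof}

\subsection{Compactness}\label{sec:compact}
To pass from bounded eigenvalues to bounded representations we use a standard argument with minimal vectors; compare \cite{RS}.

\begin{lemma}\label{lem:minimal}
Let $\Delta$ be a finitely generated group, and let $Q\subset\Hom(\Delta,G)$ be closed and invariant under conjugation by $G_0$. If $\rho\mapsto\tr\rho(g)$ is bounded on $Q$ for each $g\in\Delta$, then $Q/G_0$ is compact.
\end{lemma}

\begin{proof}
Fix a finite generating set closed under inversion, and identify a representation with the tuple $A=(A_g)$ of images of the generators. Then $Q$ is closed in the space of tuples of matrices. Set $|A|^2=\sum_g\tr(A_gA_g^T)$. Call $A\in Q$ \emph{minimal} if it minimizes the norm on its $G_0$-orbit. The closure of every orbit contains a minimal tuple. If minimal tuples are bounded then every orbit meets a fixed compact subset of $Q$, and we are done.

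Let $J=\diag(1,1,1,-1,-1)$ and
\[\mu(A)=\sum_g(A_gA_g^T-A_g^TA_g).\]
Since $A_{g^{-1}}=JA_g^TJ$, the symmetric matrix $\mu(A)$ anticommutes with $J$, and so it lies in $\fg$. The derivative of $|A|^2$ under conjugation by $\exp(t\mu(A))$ at $t=0$ is $2\tr(\mu(A)^2)$. Hence $\mu(A)=0$ when $A$ is minimal.

Suppose that minimal tuples are unbounded. A limit of their normalizations is a tuple $B$ with $|B|=1$ and $\mu(B)=0$. By the hypothesis, every non-empty product of the matrices $B_g$ has trace zero. These matrices therefore generate a nilpotent algebra, and they are strictly upper triangular in some Euclidean orthonormal basis. In this basis
\[\tr\big(\diag(1,2,3,4,5)\,\mu(B)\big)=\sum_g\sum_{i<j}(i-j)(B_g)_{ij}^2<0,\]
a contradiction.
\end{proof}

The first half of the next proposition is Theorem \ref{thm:compact}.

\begin{proposition}\label{prop:compact}
Let $M$ be a closed, orientable, hyperbolic 3-manifold which is not Haken. Then $\QF/G_0$ is compact. If $M$ has an involution as in Section \ref{sec:strategy} then $Z$ is also compact.
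\end{proposition}

\begin{proof}
Let $\rho\in\QF$. By Proposition \ref{prop:existence} it has a convex pair. By Lemma \ref{lem:pair} (3) we can apply Lemma \ref{lem:BP} to both of its metrics. Proposition \ref{prop:inequality} then gives
\[\lambda_\rho(g)\leq2L\|g\|\qquad\text{for all }g\in\pi,\]
with $L$ independent of $\rho$. By Fact \ref{fact:barbot} (2), the eigenvalues of $\rho(g)$ are bounded on $\QF$ for each $g\in\pi$. If $g\in\Gamma$ then $g^2\in\pi$, so the eigenvalues of $\rho(g)$ are bounded on $R$. Connected components are closed, so Lemma \ref{lem:minimal} applies to $\QF$ and to $R$.
\end{proof}

\subsection{The dimension count}\label{sec:count}
We return to the setting of Section \ref{sec:strategy}. Let $z_0\in Z$ be the class of $\rho_0$.

\begin{lemma}\label{lem:fixed}
The point $z_0$ is the only fixed point of $\tau$ in $Z$.
\end{lemma}

\begin{proof}
It is fixed because $\tau$ commutes with $\OO(3,1)$. Suppose that the class of $\rho\in R$ is fixed. Then an element of $\tau G_0$ centralizes $\rho$. This element is not $\pm1$, so by Lemma \ref{lem:limit:set} (2) and (3) the restrictions of $\rho$ and $\rho_0$ to $\pi$ are conjugate in $G$. The centralizer of $\rho_0$ meets every component of $G$. Hence, after conjugating by an element of $G_0$, we may assume that the restrictions agree.

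Now $\rho(\sigma_0)\sigma_0^{-1}$ centralizes $\rho_0(\pi)$. Thus $\rho(\sigma_0)$ is one of $\sigma_0,-\sigma_0,\tau\sigma_0,-\tau\sigma_0$, whose traces are $-1,1,-3,3$. The trace of an involution is an integer, so $\tr\rho(\sigma_0)$ is constant on $R$. Therefore $\rho(\sigma_0)=\sigma_0$ and $\rho=\rho_0$.
\end{proof}

The space $Z$ may be singular. As in the construction of the Casson invariant \cite{AM}, we use a Heegaard splitting to present it as part of the intersection of two smooth manifolds. At a fixed point of $\tau$ we write $T^+$ and $T^-$ for the $(+1)$- and $(-1)$-eigenspaces of a tangent space.

\begin{lemma}\label{lem:count}
There is a smooth manifold $X$ with a smooth involution $\tau$, and there are properly embedded invariant submanifolds $A,B\subset X$, such that
\begin{enumerate}
\item $Z$ is equivariantly homeomorphic to an open subset of $A\cap B$,
\item $\dim A+\dim B-\dim X=2$,
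\item $T^+_{z_0}X=T^+_{z_0}A\oplus T^+_{z_0}B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove from $M$ small invariant open balls around the two fixed points, and let $O$ be the quotient by $\sigma$. This is a compact 3-manifold bounded by two projective planes. The complement in $\hh^3$ of the lifted balls is simply connected, so $\pi_1(O)=\Gamma$. The orientation character $\omega$ of $O$ has kernel $\pi$.

Choose a Heegaard splitting $O=W\cup_SH$. Here $W$ is connected and is obtained from a collar of $\partial O$ by attaching $k+1$ one-handles, while $H$ is a handlebody. Then $\chi(S)=-2k$ and
\[\pi_1(W)=\zz/2*\zz/2*F_k,\qquad\pi_1(H)=F_{k+1},\]
where $F_j$ denotes the free group of rank $j$. The group $\pi_1(S)$ surjects onto both of these groups and onto $\Gamma$. By van Kampen's theorem,
\begin{equation}\label{eqn:intersection}
\Hom(\Gamma,G)=\Hom(\pi_1(W),G)\cap\Hom(\pi_1(H),G)\subset\Hom(\pi_1(S),G).
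\end{equation}

Let $\mathcal U_0\subset\Hom(\pi_1(S),G)$ be the open set of representations which preserve no non-zero totally isotropic subspace. The group $G_0$ acts properly on $\mathcal U_0$. Indeed, suppose that $\rho_i\to\rho$ and $h_i\rho_ih_i^{-1}\to\rho'$ with $|h_i|\to\infty$. A limit $h$ of $h_i/|h_i|$ is non-zero and satisfies $h\rho=\rho'h$. Its image is totally isotropic and $\rho'$-invariant, so $\rho'\notin\mathcal U_0$.

Let $\mathcal U\subset\mathcal U_0$ consist of the representations $\rho$ whose stabilizer in $G_0$ is trivial and for which $H^2(S;\fg_\rho)=0$. It is open and $G$-invariant. The cohomological condition says that the relator map $G^{2k+2}\to G$ of the surface group is a submersion at $\rho$; see \cite{Weil2}. Thus $\mathcal U$ is a manifold of dimension $10(2k+1)$, and $X=\mathcal U/G_0$ is a manifold of dimension $20k$. Conjugation by $\tau$ induces an involution of $X$.

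We check that $R\subset\mathcal U$. The conditions on isotropic subspaces and on stabilizers follow from Lemma \ref{lem:limit:set}. Since $S$ is two-sided, its orientation character is induced by $\omega$. By Poincar\'e duality and the non-degeneracy of the Killing form, $H^2(S;\fg_\rho)$ is dual to the space of $\Gamma$-invariant vectors in $\fg_\rho\otimes\omega$. Such a vector is fixed by $\pi$. It vanishes because the centralizer of $\rho(\pi)$ is finite.

The centralizer of $\sigma_0$ in $G$ is $\OO(3)\times\OO(2)$, so its conjugacy class has dimension 6. Hence the representations of $\pi_1(W)$ which send the generators of both factors $\zz/2$ to conjugates of $\sigma_0$ form a manifold of dimension $12+10k$. This manifold is open and closed in $\Hom(\pi_1(W),G)$ and contains $R$. The representations of $\pi_1(H)$ form a manifold of dimension $10(k+1)$. Both manifolds are properly embedded in $G^{2k+2}$, since the generators of each group are images of words in the generators of $\pi_1(S)$. Let $A$ and $B$ be the quotients by $G_0$ of their intersections with $\mathcal U$. Then
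\[\dim A=10k+2,\qquad\dim B=10k,\]
which proves (2). A real algebraic set has finitely many components, so $R$ is open in $\Hom(\Gamma,G)$. Together with \eqref{eqn:intersection} this proves (1).

The tangent spaces of $X,A,B$ at $z_0$ are $H^1(S;\fg)$, $H^1(W;\fg)$, $H^1(H;\fg)$. The $(+1)$-eigenspace of $\tau$ in $\fg$ is $\fh=\mathfrak{so}(3,1)$. Thus the spaces $T^+$ are the same cohomology groups with coefficients in $\fh$. The $(-1)$-eigenspace of $\sigma_0$ in $\fh$ has dimension 3, and $H^0(S;\fh)=H^2(S;\fh)=0$. It follows that
\[\dim H^1(S;\fh)=12k,\qquad\dim H^1(W;\fh)=3+3+6k-6=6k,\qquad\dim H^1(H;\fh)=6k.\]
By the Mayer--Vietoris sequence, the last two spaces intersect in $H^1(\Gamma;\fh)$. This injects into $H^1(\pi;\fh)$, which vanishes by Calabi--Weil rigidity \cite{Weil1,Weil2}. This proves (3).
\end{proof}

\subsection{The parity argument}\label{sec:parity}
We now apply the two-dimensional case of the theorem of Conner and Floyd \cite{CF} that an involution of a closed manifold of positive dimension cannot have exactly one fixed point.

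\begin{proposition}\label{prop:noncompact}
In the setting of Section \ref{sec:strategy}, the space $Z$ is not compact.
\end{proposition}

\begin{proof}
Suppose that $Z$ is compact, and let $X,A,B$ be as in Lemma \ref{lem:count}. Choose an invariant tubular neighborhood of $B$. On an invariant open neighborhood of $Z$ in $A$, it presents $A\cap B$ as the zero set of an equivariant section $f$ of an equivariant vector bundle $E$, namely the pullback of the normal bundle of $B$. The rank of $E$ is $\dim A-2$. Since $Z$ is compact and is open in $A\cap B$, it has a compact invariant neighborhood $A_0\subset A$ in which the zero set of $f$ is exactly $Z$. By Lemma \ref{lem:fixed}, the only zero of $f$ in $A_0$ fixed by $\tau$ is $z_0$. All perturbations below are taken small enough to create no zeros on the frontier of $A_0$.

Near $z_0$ choose equivariant coordinates $(x^+,x^-)\in T^+_{z_0}A\oplus T^-_{z_0}A$, and an equivariant trivialization of $E$ with fiber $E^+\oplus E^-$. The derivative of $f$ at $z_0$ maps $T^\pm_{z_0}A$ to $E^\pm$. By Lemma \ref{lem:count} (3), the map $T^+_{z_0}A\to E^+$ is an isomorphism. Hence
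\[\dim T^-_{z_0}A=\dim E^-+2.\]
Add to $f$ a small generic linear map $T^-_{z_0}A\to E^-$, evaluated on $x^-$ and multiplied by an invariant bump function which is supported in the chart and equals 1 near $z_0$. The new section is equivariant, and it is transverse to zero in a neighborhood of $z_0$. It agrees with $f$ on the fixed set of $\tau$, so $z_0$ remains its only fixed zero in $A_0$.

The zeros at which transversality fails now form a compact subset of the interior of $A_0$ on which $\tau$ acts freely. A further perturbation, made in the quotient and supported near this subset, achieves transversality everywhere. The resulting zero set in $A_0$ is a closed surface $Z'$, possibly disconnected or non-orientable, on which $\tau$ has exactly one fixed point.

Remove a small invariant open disk around this point and take the quotient. We obtain a compact surface with a single boundary circle, and a double cover of it which is non-trivial over that circle. This is impossible, since the circle is zero in homology with $\zz/2$ coefficients.
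\end{proof}

A non-Haken manifold satisfying the hypotheses of the Main Theorem would, by Lemma \ref{lem:reduction}, be as in Section \ref{sec:strategy}. Propositions \ref{prop:compact} and \ref{prop:noncompact} would then contradict each other. This proves the result.

\begin{thm:main}
Every closed, orientable, aspherical 3-manifold which admits an orientation-reversing involution is Haken.\qed
\end{thm:main}

\begin{remark}
The proof of Lemma \ref{lem:reduction} only uses that the square of the given homeomorphism is homotopic to the identity. The Main Theorem holds under this weaker assumption.
\end{remark}

\begin{remark}\label{rem:vol3}
The hyperbolic manifold known as Vol3 is not Haken \cite{Reid}, and it has orientation-reversing isometries \cite{HW}. Thus the Main Theorem does not extend to symmetries of arbitrary order. The same manifold has a curve of projective deformations \cite{CLTh}. So a character variety of positive dimension in a group of higher rank does not, by itself, produce an incompressible surface.
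\end{remark}

\subsection{Further questions}
Our proof gives no control over the surface which it produces, and Theorem \ref{thm:compact} does not exclude compact families of deformations.

\begin{question}
Let $M$ be a closed, orientable, hyperbolic 3-manifold.
\begin{enumerate}
\item If $M$ has an orientation-reversing involution with two fixed points, is there a topological construction of an incompressible surface in $M$?
\item If $M$ is not Haken, is $\QF/G_0$ a single point?
\end{enumerate}
\end{question}

A positive answer to (2) would be an anti-de Sitter counterpart of Kapovich's conjecture.

\end{document}
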